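\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}\newcommand{\Sc}{\mathcal S}
\newcommand{\Nb}{\mathsf N}\newcommand{\Id}{\mathrm{Id}}\newcommand{\lr}{\mathrm{lr}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}
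\newcommand{\stepp}{\par\smallskip\noindent$\bullet$\quad}

\begin{document}

\title[The mean wave in a random medium]{Low frequency asymptotics and local decay for the mean wave in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger and wave equations in a medium filled with Poisson grains of random size, possibly with an additional long range perturbation. The coefficients are only measurable, they have no limit at infinity, and the contrast and the density are arbitrary. We prove a limiting absorption principle for the mean resolvent and all its powers, down to zero frequency, with the homogenized resolvent as leading term. Hence the low frequency part of the mean solution decays locally at the Euclidean rate, for all times. In the stationary case we also show that near the dispersion surface the self-energy is smooth up to the real axis, where it obeys Rayleigh's law. The proofs rest on a commutators method in which dilations act on the law of the medium.
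\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $d\geq2$. This paper is about the large time behavior of the equations $i\partial_tu=Pu$ and $\partial_t^2u+Pu=0$ on $\R^d$, where
\[
P=-\frac1{w_*(x)}\dv G_*(x)\nabla,\qquad G_*=G+G_\lr,\qquad w_*=w+w_\lr .
\]
All coefficients are real and all matrices are symmetric. We assume that $G$, $w$, $G_*$, $w_*$ are bounded above and below by positive deterministic constants. Then $P$, defined by its quadratic form, is selfadjoint on $L^2(w_*dx)$. The pair $(G_\lr,w_\lr)$ is deterministic and of long range: for some $\rho_0>0$,
\[
|\partial^\beta G_\lr(x)|+|\partial^\beta w_\lr(x)|\leq C_\beta\jp x^{-\rho_0-|\beta|}.
\]
When it vanishes we speak of the \emph{stationary case}.

The pair $(G,w)$ is random and does not decay. Let $\Omega$ be the set of configurations $\omega\subset\R^d\times{]0,1[}\times[0,1]$ with finitely many points above each bounded subset of $\R^d$. A point $(y,r,a)$ is a grain with center $y$, size $r$ and mark $a$. We fix a real function $q\in C_0^\infty(]0,1[)$ and endow $\Omega$ with the Poisson law $\PP$ of intensity $q(r)^2\,dy\,dr\,da$. We set $D_s(y,r,a)=(e^sy,e^sr,a)$. The medium is any measurable function $(G,w)$ on $\R^d\times\Omega$, with the above bounds, such that
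\begin{enumerate}[\rm (H1)]
\item $(G,w)(x,\omega)=(G,w)(0,\omega-x)$, where $\omega-x$ is the translated configuration;
\item $(G,w)(x,\omega)$ depends only on the grains with $|y-x|<1$;
\item $(G,w)(e^sx,D_s\omega)=(G,w)(x,\omega)$ whenever $\omega$ and $D_s\omega$ belong to $\Omega$.
\end{enumerate}
The basic example is the Boolean model, where $(G,w)$ takes one value on the union of the balls $B(y,r)$ and another value outside. Random shapes, random materials and Mat\'ern rules which delete overlapping grains are also allowed. The distribution of sizes can be as narrow as one likes.

After multiplying the coefficients by a constant and making a linear change of variables, we may and do assume that $\E w=1$ and that the homogenized matrix of $G$ is $\Id$. The homogenized operator is thus $P_0=-\Delta$. We set $\bar w=\E w_*=1+w_\lr$.

\medskip

Without grains the setting is asymptotically Euclidean. After \cite{Bou,BH}, the optimal low frequency resolvent estimates and the local decay at rate $t^{-d/2}$ were obtained by Bouclet and Burq \cite{BB}. Royer \cite{Roy} then identified the leading terms, namely $(P_0-\zeta)^{-n}\bar w$ and $e^{-itP_0}\bar w$. For later developments see \cite{FR,OPT}. All these works need the coefficients to converge at infinity.

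A stationary random medium is also Euclidean at large scales, but only in the sense of homogenization. For waves this is known to be a good description up to times which are a fixed power of the wavelength \cite{BG,DGR,DG}. At weak disorder, kinetic and diffusive descriptions hold up to times which are a fixed negative power of the coupling \cite{EY,LS,ESY}. In spectral terms, these results keep the spectral parameter away from the real axis, and they do not give the limit $t\to\infty$ for fixed data in a fixed medium. On the real axis, mean resolvents are classically understood for the Cauchy potential \cite{Llo} or at strong disorder \cite{CFS}. For random potentials, Duerinckx and Shirley \cite{DS} developed a Mourre theory on the probability space and conjectured that plane waves turn into resonant modes. Their decay result concerns the kinetic time scale.

\medskip

We prove that, in the mean, the asymptotics of \cite{Roy} hold although the randomness does not decay. We write $\ip\cdot\cdot$ for the inner product of $L^2(dx)$ and $\|f\|_N=\sum_{|\beta|\leq N}\|\jp x^N\partial^\beta f\|_{L^2}$.

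\begin{theorem}\label{th:res}
There exist $E_0>0$ and $\alpha\in{]0,1[}$ with the following property. For each $n\geq1$ there are $C$ and $N$ such that for $f,g\in\Sc(\R^d)$ and $\zeta\in\C\setminus\R_+$ with $|\zeta|\leq E_0$,
\[
\big|\E\ip{(P-\zeta)^{-n}f}g-\ip{(P_0-\zeta)^{-n}\bar wf}g\big|\leq C|\zeta|^{\min(0,\frac{d+\alpha}2-n)}\|f\|_N\|g\|_N .
\]
\end{theorem}

The point is the uniformity in $\Im\zeta$. It gives estimates which are valid for all times.

\begin{theorem}\label{th:time}
Let $\chi\in C_0^\infty(]-E_0,E_0[)$ be equal to $1$ near $0$. There are $C$ and $N$ such that for $f,g\in\Sc(\R^d)$ and $t\geq0$,
\begin{align*}
\big|\E\ip{e^{-itP}\chi(P)f}g-\ip{e^{-itP_0}\bar wf}g\big|&\leq C\jp t^{-\frac{d+\alpha}2}\|f\|_N\|g\|_N,\\
\big|\E\ip{\cos(t\sqrt P)\chi(P)f}g-\ip{\cos(t\sqrt{P_0})\bar wf}g\big|&\leq C\jp t^{-d-\alpha}\|f\|_N\|g\|_N.
\end{align*}
In the stationary case there is $\delta_0>0$, depending only on $d$ and $q$, such that one can take $\chi\equiv1$ if $|G-\Id|+|w-1|\leq\delta_0$.
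\end{theorem}

In particular $\E\ip{e^{-itP}\chi(P)f}g=(4\pi it)^{-d/2}\int\bar wf\int\overline g+O(t^{-(d+\alpha)/2})$, so the rate $t^{-d/2}$ is exact.

\medskip

Our third theorem describes the mean wave at a given wave vector in the stationary case. There $\E(-\dv G\nabla-\zeta w)^{-1}$ is a Fourier multiplier, whose symbol has the form (see Section~\ref{sec:strategy})
\begin{equation}\label{def:m}
m(\zeta,\xi)=\int_{\R_+}\frac{d\mu_\xi(E)}{E-\zeta}=\frac1{M(\zeta,\xi)} .
\end{equation}
The positive measure $\mu_\xi$ is the spectral function and $|\xi|^2-\zeta-M$ is the self-energy of Dyson's equation. We set
\begin{equation}\label{def:Gamma}
\Gamma(E,\xi)=\frac{\pi|\mathbb S^{d-1}|}{2(2\pi)^d}\,E^{\frac d2}\Big(\frac1d\,\E|\mathsf A\xi|^2+E\,\E\,\mathsf b^2\Big),
\end{equation}
where the random matrix $\mathsf A$ and the random number $\mathsf b$ are static quantities defined in \eqref{def:Ab}. We have $\E\,\mathsf b^2=\int\operatorname{Cov}(w(0),w(x))\,dx$. So $\Gamma>0$, for instance, in every Boolean model with $q\not\equiv0$ where $w$ takes two different values.

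\begin{theorem}\label{th:dyson}
In the stationary case there exist $E_0>0$ and $\alpha\in{]0,1[}$ such that the limit $M(E+i0,\xi)$ exists and is smooth for $0<E\leq E_0$ and $|\xi|\leq2\sqrt E$. In this region we have, for all $k$ and $\beta$,
\begin{align*}
\big|\partial_E^k\partial_\xi^\beta\big(\Re M(E+i0,\xi)-|\xi|^2+E\big)\big|&\leq C_{k,\beta}\,E^{\frac{2+\alpha-|\beta|}2-k},\\
\big|\partial_E^k\partial_\xi^\beta\big(\Im M(E+i0,\xi)+\Gamma(E,\xi)\big)\big|&\leq C_{k,\beta}\,E^{\frac{d+2+\alpha-|\beta|}2-k}.
\end{align*}
\end{theorem}

The second estimate is Rayleigh's law, here as a pointwise statement on the real axis. It shows that the spectral function has a Lorentzian peak, and it controls the damping of a plane wave arbitrarily far beyond the mean free time.

\begin{corollary}\label{cor}
In the stationary case, assume that $\Gamma_\xi:=\Gamma(|\xi|^2,\xi)$ is positive for $\xi\neq0$, so that $\Gamma_\xi\simeq|\xi|^{d+2}$. Let $\chi\in C_0^\infty(]\frac14,\infty[)$ with $\chi(1)=1$. For small $\xi\neq0$ there is a real number $E(\xi)=|\xi|^2+O(|\xi|^{2+\alpha})$ such that for all $N$ and all $t\geq0$,
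\[
\Big|\int e^{-itE}\chi\big(E/|\xi|^2\big)\,d\mu_\xi(E)-e^{-itE(\xi)-t\Gamma_\xi}\Big|\leq C_N|\xi|^\alpha\jp{t\Gamma_\xi}^{-N}.
\]
\end{corollary}

These results concern the mean amplitude. They say nothing about the mean intensity or about the almost sure spectral type of $P$. We do not optimize $\alpha$ and $N$, so \cite{Roy} is more precise when there are no grains. The randomness of the sizes is essential in the proof.

\medskip

Let us describe the method. The commutator of $P$ with the generator of dilations contains $x\cdot\nabla G$, which is singular and grows at infinity. But a dilation of the medium only changes the intensity of the Poisson process. We view an expectation as a matrix element in a tensor product over unit cells, as in the augmented space formalism \cite{Moo}. A change of intensity is then a rotation in each factor, and its commutator with $G(x)$ is bounded uniformly in $x$. The general idea of trading the spectral parameter for a change of law is familiar from \cite{Weg,CFS}.

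This commutator is small only if the contrast is. Its homogenized value, however, is zero, since dilations do not change the homogenized matrix. To use this fact for all configurations, including the atypical ones, we modify the rotations on large blocks so that they only act on states in which the block homogenizes. This gives a Mourre estimate at any contrast.

For Theorem \ref{th:dyson} we must also keep $\xi$ fixed while dilating. We do this with a gauge transformation which divides the cost of the dilation of $\xi$ by three. It is an operator version of the fact that an irreducible path crosses the gap between its ends three times, which is behind Bourgain's static estimate \cite{Bg,KL}.

\subsection*{Organization of the paper}
Section \ref{sec:strategy} reduces Theorems \ref{th:res} and \ref{th:dyson} to two propositions. The rotations are constructed in Section \ref{sec:prelim}. Section \ref{sec:elliptic} contains the homogenization arguments and Section \ref{sec:mourre} the Mourre estimate. The time dependent statements are proved in Section \ref{sec:time}.

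\section{Strategy for low frequency asymptotics}\label{sec:strategy}

We prove separately that the mean spectral quantities are smooth, with no information on their size, and that their local averages are close to the expected ones. Then we interpolate. In the proofs $\alpha>0$ may decrease, and $C$ and $N$ may increase, from line to line.

For $h>0$ we write $G_h=G(\cdot/h)$, and similarly for the other coefficients. We denote by $P_h$ the corresponding operator and set
\[
R_h(z)=(-\dv G_h\nabla-zw_h)^{-1},\qquad \eta=|\Im z| .
\]
The symbol of $\E R_h(z)$ is $m_h(z,\xi)=h^2m(h^2z,h\xi)$. The map $\xi\mapsto e^{-ix\cdot\xi}R_h(z)e^{ix\cdot\xi}$ is smooth in operator norm. Hence $m_h$ is smooth in $\xi$, with $|\partial_\xi^\beta m_h|\leq C_\beta\eta^{-1-|\beta|}$ for bounded $z$. In the variable $z$ it is a Nevanlinna function, bounded by $C/\operatorname{dist}(z,\R_+)$ and comparable to $(|\xi|^2-z)^{-1}$ for $z<0$. This justifies \eqref{def:m} and shows that $\Im M<0$ when $\Im\zeta>0$. We write $M_h=1/m_h$, and $\mu_{h,\xi}$ for the measure which represents $m_h(\cdot,\xi)$.

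\subsection{Estimates given by the commutators method}

The following result is proved in Section \ref{sec:mourre}.

\begin{proposition}\label{prop:smooth}
There exist $h_0,r_0>0$ such that the following holds uniformly for $h\in{]0,h_0]}$ and $z\in\mathbb D=\{|z-1|<r_0,\ \Im z>0\}$.
\begin{enumerate}[\rm(i)]
\item For all $k$ we have $\big|\partial_z^k\,h^2\,\E\ip{(P-h^2z)^{-1}f}g\big|\leq C_k\|f\|_{k+3}\|g\|_{k+3}$.
\item In the stationary case, each derivative of $(M_h(z,\xi)-i)^{-1}$ with respect to $(z,\xi)$ is bounded for $|\xi|\leq\frac52$.
\end{enumerate}
\end{proposition}

\subsection{Estimates given by homogenization}

The following result is proved in Section \ref{sec:twoscale}. We use the unitary Fourier transform.

\begin{proposition}\label{prop:hom}
There exist $\alpha,C,N>0$ such that the following holds for $h\in{]0,1]}$, $f,g\in\Sc$ and real $\chi\in C_0^\infty(]0,2[)$.
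\begin{enumerate}[\rm(i)]
\item $\big|\E\ip{\chi(h^{-2}P)f}g-\ip{\chi(h^{-2}P_0)\bar wf}g\big|\leq Ch^{d+\alpha}\|\chi\|_{C^N}\|f\|_N\|g\|_N$.
\item $\big|m_h(z,\xi)-(|\xi|^2-z)^{-1}\big|\leq Ch^\alpha\eta^{-N}$ for $|z|,|\xi|\leq3$.
\item In the stationary case, assume that $|\xi|\leq3$ and $|\xi|^2\notin\supp\chi$ for $\xi\in\supp\hat f$. Set
\[
X=\iint\chi(E)^2|\hat f(\xi)|^2d\mu_{h,\xi}(E)\,d\xi,\qquad X_0=\iint\chi(E)^2|\hat f(\xi)|^2\frac{\Gamma(E,\xi)}{\pi(|\xi|^2-E)^2}\,dE\,d\xi
\]
and $\varpi=\sup_{\xi\in\supp\hat f}\mu_{h,\xi}(\supp\chi)$. Then
\[
|X-h^dX_0|\leq C(h^\alpha+\varpi)X+Ch^{d+\alpha}\|\chi\|_{C^N}^2\|f\|_N^2 .
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems \ref{th:res} and \ref{th:dyson}}

Let $\theta$ be a smooth function with integral $1$ supported in the unit ball of $\R^j$, and let $\theta_\delta=\delta^{-j}\theta(\cdot/\delta)$. For a smooth function $F$ and any $N$ we have
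\begin{equation}\label{int1}
|F(p)|\leq C_N\Big(\sup_{B(p,\delta)}|F*\theta_\delta|+\delta^N\sup_{B(p,2\delta)}|\nabla^NF|\Big),
\end{equation}
and, in one variable,
\begin{equation}\label{int2}
\sup_{[-2\delta,2\delta]}|F|\leq C_N\Big(\sup_{[\delta,2\delta]}|F|+\delta^N\sup_{[-2\delta,2\delta]}|F^{(N)}|\Big).
\end{equation}
Indeed, by scaling and Taylor's formula it suffices to take $\delta=1$ and polynomials of degree less than $N$, on which the first term of each right-hand side is a norm. We also use the following consequence of the Landau--Kolmogorov inequalities:
\begin{equation}\label{int3}
\text{if $F_h=O(h^p)$ in $C^0$ and $F_h=O(1)$ in every $C^N$, then $F_h=O(h^{p'})$ in every $C^k$, for all $p'<p$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:res}]
We can take $f$ and $g$ real. Consider the difference between the mean spectral measure of $P$ for $(f,g)$ and the spectral measure of $P_0$ for $(\bar wf,g)$. It is a finite measure on $\R_+$, with no atom at $0$ since both operators are injective. By Proposition \ref{prop:smooth}(i) it has a smooth density $\varrho$ on $]0,h_0^2]$. Moreover $F_h(E)=h^2\varrho(h^2E)$ is bounded in each $C^k$ on a fixed neighborhood of $1$, by $C\|f\|_N\|g\|_N$ with $C$ and $N$ depending on $k$.

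Proposition \ref{prop:hom}(i) gives $|F_h*\theta_\delta|\leq Ch^{d+\alpha}\delta^{-C}\|f\|_N\|g\|_N$. We choose $\delta=h^{\alpha/2C}$ and apply \eqref{int1} at a large order. This shows that $F_h=O(h^{d+\alpha/2})$ near $1$. By \eqref{int3} we get, with a new $\alpha\in{]0,1[}$ independent of $k$,
\begin{equation}\label{density}
|\varrho^{(k)}(E)|\leq C_kE^{\frac{d+\alpha}2-1-k}\|f\|_{N_k}\|g\|_{N_k},\qquad0<E\leq h_0^2 .
\end{equation}
We set $E_0=h_0^2/4$ and use a smooth dyadic partition of unity. In $\int(E-\zeta)^{-n}\varrho(E)\,dE$, the piece $E\simeq2^{-j}$ contributes $O\big(2^{-j(d+\alpha)/2}(2^{-j}+|\zeta|)^{-n}\big)$, because the Cauchy transform of a function in $C_0^\infty$ has bounded derivatives on $\C\setminus\R$. The part $E\geq2E_0$ of the measure contributes $O(1)$. We conclude by summing over $j$, since $(d+\alpha)/2$ is not an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dyson}]
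We work for small $h$ on a fixed neighborhood of $\{E=1,\ |\xi|\leq2\}$, which we shrink finitely many times.

\stepp We have $(M_h-i)^{-1}=m_h/(1-im_h)$, and the map $m\mapsto m/(1-im)$ is $1$-Lipschitz on the upper half-plane. We compare the points $E+i0$ and $E+i\eta$. Propositions \ref{prop:smooth}(ii) and \ref{prop:hom}(ii) give
\[
\big|(M_h-i)^{-1}(E+i0,\xi)-(|\xi|^2-E-i)^{-1}\big|\leq C\eta+Ch^\alpha\eta^{-N}.
\]
We take for $\eta$ a small power of $h$. Then $(M_h-i)^{-1}$ stays away from $0$. So $M_h$ has a boundary value, which is bounded in every $C^k$, and
\begin{equation}\label{M0}
M_h(E+i0,\xi)=|\xi|^2-E+O(h^\alpha).
\end{equation}

\stepp Let $\delta$ be a small power of $h$. In the region $\big||\xi|^2-E\big|\geq\delta/2$, the measure $\mu_{h,\xi}$ has the density $\varrho_h=-\Im M_h/(\pi|M_h|^2)$. By \eqref{M0} we have there $\varrho_h\leq Ch^\alpha\delta^{-2}$ and $|\nabla^N\varrho_h|\leq C_N\delta^{-N-1}$. Set
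\[
F_h=\varrho_h-\frac{h^d\,\Gamma}{\pi(|\xi|^2-E)^2}.
\]
We choose $\theta$ of the form $\theta_1(E)^2\theta_2(\xi)^2$ and apply Proposition \ref{prop:hom}(iii) when $\chi^2|\hat f|^2=\theta_{\delta^2}(p-\cdot)$. Since $\varpi\leq Ch^\alpha$, the term in $X$ can be absorbed, and $|F_h*\theta_{\delta^2}|\leq Ch^{d+\alpha}\delta^{-C}$. We apply \eqref{int1} at the scale $\delta^2$. The remainder is $O(\delta^{N-1})$ with $N$ arbitrary, so $|F_h|\leq Ch^{d+\alpha}\delta^{-C}$ for $\big||\xi|^2-E\big|\geq\delta$. With \eqref{M0} this gives, in the same region,
\[
|\Im M_h(E+i0,\xi)+h^d\,\Gamma(E,\xi)|\leq Ch^{d+\alpha}\delta^{-C}.
\]
The function on the left is bounded in every $C^k$ across the surface $E=|\xi|^2$. So \eqref{int2}, applied in the variable $E-|\xi|^2$, extends this bound to $\big||\xi|^2-E\big|\leq\delta$.

\stepp We fix the power which defines $\delta$ so that $\delta^{-C}\leq h^{-\alpha/2}$, and we apply \eqref{int3} to the last bound and to \eqref{M0}. The theorem follows, since $M(h^2z,h\xi)=h^2M_h(z,\xi)$ and $\Gamma(h^2E,h\xi)=h^{d+2}\Gamma(E,\xi)$.
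\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Dilation of the law}\label{sec:law}

For small real $s$, the law $\PP_s$ of $D_s\omega$ is the Poisson law associated with $q_s(r)=e^{-(d+1)s/2}q(e^{-s}r)$. By (H3), under $\PP_s$ the mean of $w$ is still $1$ and the homogenized matrix of $G$ is still $\Id$.

We identify $c\in\Z^d$ with the \emph{cell} $c+[0,1[^d$. Let $\mathfrak h$ be the $L^2$ space of the Poisson process of unit intensity on $[0,1[^d\times{]0,1[}\times[0,1]$. With respect to this process, the configuration above a cell has under $\PP_s$ the density $\psi_s^2$, where
\[
\psi_s(\omega)=e^{(1-\|q_s\|^2_{L^2})/2}\prod_{(y,r,a)\in\omega}q_s(r).
\]
Since $|\partial_s^k\psi_s(\omega)|\leq C_k^{1+\#\omega}$, this is a smooth curve of real unit vectors in $\mathfrak h$.

Let $\F_s=\bigotimes_{c\in\Z^d}\mathfrak h$ be the infinite tensor product built on the reference vector $\Psi_s=\bigotimes_c\psi_s$. A bounded function of finitely many cells acts on $\F_s$ by multiplication. The map $F\mapsto F\Psi_s$ extends to an isometry from $L^2(\Omega,\PP_s)$ into $\F_s$. Its range reduces $G(x)$, $w(x)$ and the orthogonal projection on $\Psi_s$, and on this range the projection corresponds to the expectation.

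We write $\F=\F_0$ and $\Psi=\Psi_0$, and we denote by $\Pi$ the projection on $\Psi$. Let $\Nb_c$ be the projection on $\psi_0^\perp$ in the factor $c$, and let $\Nb_\Lambda=\sum_{c\in\Lambda}\Nb_c$. The joint eigenspaces of the $\Nb_c$ give a decomposition $\F=\bigoplus_S\F^S$, indexed by the finite set $S$ of \emph{excited} cells. Thus real functions of $S$ define commuting selfadjoint operators on $\F$.

\begin{lemma}\label{lem:local}
Let $X$ be a bounded operator which acts only on the factors in a set $\Lambda$ of cells, and let $\varphi\in\F$.
\begin{enumerate}[\rm(i)]
\item If $\Lambda$ is finite, then $\|X\varphi\|\leq\|X\Psi\|\|\varphi\|+\|X\|\|\Nb_\Lambda^{1/2}\varphi\|$. If moreover $\ip{X\Psi}\Psi=0$, then $|\ip{X\varphi}\varphi|\leq2\|X\|\|\varphi\|\|\Nb_\Lambda^{1/2}\varphi\|$.
\item $X$ commutes with the functions of $S\setminus\Lambda$. Hence $\|[X,Y]\|\leq2\|X\|\sup_S|Y(S)-Y(S\setminus\Lambda)|$ for any function $Y$ of $S$.
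\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ is the projection on $\ker\Nb_\Lambda$. Then $\|\varphi_1\|\leq\|\Nb_\Lambda^{1/2}\varphi\|$, $\|X\varphi_0\|=\|X\Psi\|\|\varphi_0\|$ and $\ip{X\varphi_0}{\varphi_0}=\ip{X\Psi}\Psi\|\varphi_0\|^2$. This gives (i). For (ii), note that $X$ commutes with $\Nb_c$ when $c\notin\Lambda$.
\end{proof}

The operator $\mathsf j(s)=\ip\cdot{\psi_s}\dot\psi_s-\ip\cdot{\dot\psi_s}\psi_s$ on $\mathfrak h$ is real and skew-adjoint, and $\mathsf j(s)\psi_s=\dot\psi_s$. So the solution of $\dot{\mathsf o}=\mathsf j(s)\mathsf o$, $\mathsf o(0)=1$, is unitary and maps $\psi_0$ to $\psi_s$. Let $\mathsf j_c$ be the operator $\mathsf j(0)$ acting in the factor $c$. For finite $\Lambda$ we set $J_\Lambda=\sum_{c\in\Lambda}\mathsf j_c$ and $\mathsf o_\Lambda(s)=\bigotimes_{c\in\Lambda}\mathsf o(s)$. If $X$ is a bounded function of the cells in $\Lambda$, we write $[X,J]=[X,J_\Lambda]$ and
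\begin{equation}\label{naive}
X^{(s)}=\mathsf o_\Lambda(s)^*X\mathsf o_\Lambda(s)=X+s[X,J]+O(s^2),\qquad\text{so that}\quad\ip{X^{(s)}\Psi}\Psi=\E_sX .
\end{equation}

\subsection{Commutators}

Let $L$ be a large integer. The \emph{blocks} are the cubes $L(c+[0,1[^d)$, $c\in\Z^d$. We write $o(1)$ for a quantity which tends to $0$ as $L\to\infty$, uniformly in everything else. An operator is \emph{local} if it acts on at most $3^d$ cells. This is the case for $G(x)$, $w(x)$, their square roots and their commutators with $J$. We set
\[
\tau=L^{-4d/5},\qquad\gamma=L^{-9d/10}.
\]
An operator $Y$ on $\F$ is \emph{admissible} for the block $B$ if
\begin{equation}\label{adm}
\|Y\|\leq1,\qquad\|\Nb_B^{1/2}Y\|^2\leq\gamma^{-1},\qquad\|[X,Y]\|\leq C\tau\|X\|\quad\text{for all local }X,
\end{equation}
where $C$ is a fixed large constant. Since $\gamma^{-1}=o(1)L^d$, only a small fraction of the cells of $B$ is excited in the range of $Y$. By Lemma \ref{lem:local}(ii) and the formula
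\begin{equation}\label{duhamel}
[X,e^{tJ_B}]=\int_0^te^{t'J_B}[X,J_B]e^{(t-t')J_B}\,dt',
\end{equation}
the following two operators are admissible:
\[
Z_B=(1+\gamma\Nb_B)^{-1},\qquad Y_B=Z_B\cosh(\tau J_B)Z_B^2 .
\]

\begin{proposition}\label{prop:W}
There is a smooth family of unitary operators $W_B(s)$ on $\bigotimes_{c\in B}\mathfrak h$, with $W_B(0)=1$, which maps $\bigotimes_B\psi_0$ to $\bigotimes_B\psi_s$ and whose derivative $J'_B$ at $s=0$ satisfies, for all local $X$,
\[
\big\|[X,J_B']-Z_B[X,J_B]Y_B\big\|\leq o(1)\|X\| .
\]
\end{proposition}

\begin{proof}
We drop the index $B$ and write $\Psi$ for $\bigotimes_B\psi_0$. Let $K=\tau^{-1}Z^2\sinh(\tau J)Z^2$. This operator is real and skew-adjoint. Since $[X,J]$ is local, \eqref{duhamel} gives $[X,e^{\pm\tau J}]=\pm\tau[X,J]e^{\pm\tau J}+O(\tau^2)\|X\|$. Commutators of local operators with $Z$ are $O(\gamma)$. Hence
\[
[X,K]=Z[X,J]Y+O(\tau+\gamma/\tau)\|X\| ,
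\]
and $\tau+\gamma/\tau=o(1)$.

In the state $\Psi$, the commuting observables $i\mathsf j_c$ are independent, bounded and centered. Therefore $\|J\Psi\|\leq CL^{d/2}$ and $\|J^3\Psi\|\leq CL^{3d/2}$. We also have $Z\Psi=\Psi$ and $ZJ\Psi=(1+\gamma)^{-1}J\Psi$. So $\varphi=(J-K)\Psi$ satisfies
\[
\|\varphi\|\leq C\gamma L^{d/2}+C\tau^2L^{3d/2}=o(1).
\]
It is orthogonal to $\Psi$, because $J-K$ is real and skew-adjoint. We set $J'=K+\ip\cdot\Psi\varphi-\ip\cdot\varphi\Psi$. Then $J'$ is skew-adjoint, $\|J'-K\|=o(1)$ and $(J'-J)\Psi=0$. The family $W(s)=\mathsf o_B(s)e^{s(J'-J)}$ has the required properties.
\end{proof}

The product $W(s)=\bigotimes_BW_B(s)$ is a unitary map from $\F$ to $\F_s$ which sends $\Psi$ to $\Psi_s$. The operators $W(s)^*G(x)W(s)$ and $W(s)^*w(x)W(s)$ act only on the block of $x$ and its neighbors. For fixed $L$ they are smooth in $s$, uniformly in $x$. Their derivatives at $0$ are
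\[
\dot G(x)=\sum_B[G(x),J'_B],\qquad\dot w(x)=\sum_B[w(x),J'_B].
\]
By Proposition \ref{prop:W}, $\dot G$ and $\dot w$ are bounded uniformly in $x$ and $L$.

\section{Elliptic regularity and homogenization}\label{sec:elliptic}

\subsection{Proof of Proposition \ref{prop:hom}}\label{sec:twoscale}

We use two known results on stationary, symmetric, uniformly elliptic fields with finite range of dependence.
\begin{enumerate}[\rm(a)]
\item There are correctors $\phi_i$ and skew-symmetric matrices $\sigma_i$, with stationary gradients, such that $G(e_i+\nabla\phi_i)=e_i+\dv\sigma_i$ and $\E\int_{B(x,1)}|(\phi,\sigma)|^2\leq C\log(2+|x|)$. See \cite[Corollary 1]{GO} or \cite[Chapters 4 and 6]{AKM}.
\item There are identically distributed random variables $\mathcal X_c$, with finite moments of all orders, such that $\int_{c+[-1,2]^d}|\nabla v|^2\leq\mathcal X_c\fint_{B(c,\ell)}|\nabla v|^2$ whenever $\ell\geq2\sqrt d$ and $\dv G\nabla v=0$ in $B(c,\ell)$. This is the large scale Lipschitz estimate of \cite{AS}, see \cite[Theorem 3.3]{AKM}.
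\end{enumerate}
Let $\Phi$ be the matrix with columns $e_i+\nabla\phi_i$. By (b) and the ergodic theorem, $\int_{[-1,2]^d}|\Phi|^2$ has moments of all orders.

An exponent $c$ means that the configuration above the cell $c$ has been replaced by an independent copy. Let $\E_{\leq c}$ be the conditional expectation given the original configuration above the cells $c'\leq c$, in lexicographic order. For $F\in L^2(\Omega)$, the terms $\E_{\leq c}(F-F^c)$ are the martingale differences of $F$, so
\begin{equation}\label{mart}
\Var F=\sum_c\E\big|\E_{\leq c}(F-F^c)\big|^2 .
\end{equation}
The use of this formula in homogenization is standard, see for instance \cite{BSW}. We set
\begin{equation}\label{def:Ab}
A_c=\int\Phi^{\mathsf T}(G-G^c)\Phi^c,\qquad b_c=\int(w-w^c),\qquad(\mathsf A,\mathsf b)=\E_{\leq0}(A_0,b_0).
\end{equation}
The integrands are supported in $c+[-1,2]^d$. The expression of $\E\,\mathsf b^2$ given in the introduction follows from \eqref{mart} applied to the integral of $w$ on a large cube.

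For a random field $V$ we set $\square_c=h(c+[-1,2]^d)$ and
\[
[V]_{j,p}=\Big(\sum_ch^d\jp{hc}^{-jp}\,\E\Big(\fint_{\square_c}|V|^2\Big)^{j/2}\Big)^{1/j}.
\]

\begin{lemma}\label{lem:twoscale}
Let $p\in\R$ and assume that $|\partial^\beta f|\leq\jp x^p$ for $|\beta|\leq2$. Let $|z|\leq3$, $u=R_h(z)f$ and $u_0=(P_0-z)^{-1}f$. Then $|u|\leq C\eta^{-C}\jp x^p$ and $\E(\fint_{\square_c}|\nabla u|^2)^3\leq C\eta^{-C}\jp{hc}^{6p}$. Moreover, for $j=2$ and $j=4$,
\[
[u-u_0]_{j,p+d+1}+[\nabla u-\Phi_h\nabla u_0]_{j,p+d+1}\leq Ch^{1/8}\eta^{-C}.
\]
\end{lemma}

\begin{proof}
\stepp We conjugate by powers of $\jp{\epsilon\eta(x-x_0)}$, with $\epsilon$ small. This shows that $R_h(z)$ maps $H^{-1}$ to $H^1$ with any polynomial weight centered at any point $x_0$, with norm at most $C\eta^{-C}$. This defines $u$, and the De Giorgi estimate gives the pointwise bound. The same bound holds for $u_0$ and its derivatives of order at most $2$.

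\stepp Near $hc$, both $u$ and $\dv G_h\nabla u$ are bounded by $D=C\eta^{-C}\jp{hc}^p$. Let $B_k$ be the ball of center $hc$ and radius $\ell_k=2^{k+1}\sqrt d\,h$, for $k\geq0$ and up to a radius of order $1$. Let $v_k$ be $G_h$-harmonic in $B_k$ and equal to $u$ on $\partial B_k$. The quadratic means of $\nabla(u-v_k)$ and $\nabla(v_k-v_{k+1})$ on $B_k$ are $O(\ell_kD)$. On the last ball, the quadratic mean of $\nabla v_k$ is $O(D)$ by the Caccioppoli inequality. We apply (b) to the last $v_k$ and to the differences $v_k-v_{k+1}$. Summing, we get $\fint_{\square_c}|\nabla u|^2\leq C(1+\mathcal X_c)D^2$.

\stepp The function $\tilde u=u_0+h\phi_i(\cdot/h)\partial_iu_0$ satisfies
\[
(-\dv G_h\nabla-zw_h)\tilde u-f=-h\dv\big((\phi_iG-\sigma_i)(\cdot/h)\nabla\partial_iu_0\big)-zw_h(\tilde u-u_0)-z(w_h-1)u_0 .
\]
Let $w^\sharp$ be the average of $w_h$ on the cubes of a grid of mesh $h^{1/2}$. By the Poincar\'e inequality, $(w_h-w^\sharp)u_0$ is of size $h^{1/2}$ in the weighted space $H^{-1}$. By independence, $\E|w^\sharp-1|^2\leq Ch^{d/2}$. Together with (a), this gives the last estimate of the lemma for $j=2$, with $h^{1/2}$ in place of $h^{1/8}$. For $j=6$ the left-hand side is at most $C\eta^{-C}$ by the first two steps. The case $j=4$ follows from H\"older's inequality.
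\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
We use the Helffer--Sj\"ostrand formula. It writes $K=\chi(P_h)w_{*,h}^{-1}$ as an integral of $(P_h-z)^{-1}w_{*,h}^{-1}$ on $\{|z|\leq3\}$, against a density bounded by $C_N\|\chi\|_{C^{N+1}}\eta^N$. This absorbs the negative powers of $\eta$.

\stepp For (ii) we apply Lemma \ref{lem:twoscale} to $\E\ip{R_h(z)f}f$, where $|\hat f|^2$ is a bump of integral $1$ and width $\delta$ at $\xi$. We get the bound $C\delta\eta^{-2}+Ch^{1/8}(\delta\eta)^{-C}$, and we take for $\delta$ a small power of $h$.

\stepp We prove (i). Let $f\in\Sc$ and $u=R_h(z)f$. By the resolvent identity and Lemma \ref{lem:twoscale}, we have in $L^2(\Omega\times\R^d)$
\[
\|(P_h-z)^{-1}w_{*,h}^{-1}f-u\|\leq C\eta^{-1}\big\|\jp{x/h}^{-\rho_0}(|u|+|\nabla u|)\big\|\leq Ch^\alpha\eta^{-C}\|f\|_N .
\]
Hence $\|Kf-\chi(P_0)f\|\leq Ch^\alpha\|\chi\|_{C^N}\|f\|_N$ in the same space.

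By the De Giorgi--Nash--Moser theory, a large power of $(1+P_h)^{-1}$ maps $L^2$ to the bounded H\"older functions, and $L^1$ to $L^2$, uniformly in $h$ and $\omega$. So the symmetric kernel $k_h$ of $K$ is bounded in $C^{\alpha}(\R^{2d})$ by $C\|\chi\|_\infty$. Let $k_0$ be the kernel of $\chi(P_0)$. We test the previous estimate on approximate identities whose width is a small power of $h$, and obtain
\[
\E|k_h(0,0)-k_0(0,0)|\leq Ch^\alpha\|\chi\|_{C^N}.
\]
The kernel of $\chi(h^{-2}P)$ is $h^dk_h(hx,hy)w_*(y)$. Thus both terms in (i) are equal to $h^dk_0(0,0)\int\bar wf\int\overline g$, up to the stated error.

\stepp We turn to (iii). Let $v=Kf$ and $\mathcal N=\|\chi\|_{C^N}\|f\|_N$. Then $X=\E\int w_h|v|^2$. We have $\|\nabla v\|\leq C\|v\|$ by spectral localization, and $|v|\leq C\mathcal N\jp x^{-d}$ by Lemma \ref{lem:twoscale}. The Poincar\'e inequality gives $\big|\int(w_h-w^\sharp)|v|^2\big|\leq Ch^{1/2}\|v\|^2$. Hoeffding's inequality gives $\PP(|w^\sharp(x)-1|>h^{1/4})=O(h^\infty)$. Next, $\|\E v\|^2\leq\varpi X$ by the Cauchy--Schwarz inequality for $\mu_{h,\xi}$. Finally, the frequencies larger than $\Lambda$ contribute at most $C\Lambda^{-2}X$ to $\E\|v\|^2$. So for $\Lambda\geq2$,
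\begin{equation}\label{Xvar}
X=\frac1{(2\pi)^d}\int_{|k|\leq\Lambda}\Var\Big(\int ve^{-ik\cdot x}dx\Big)dk+O\big((h^{1/4}+\Lambda^{-2}+\varpi)X+h^{d+1}\mathcal N^2\big).
\end{equation}

\stepp Let $u=R_h(z)f$ and $\mathsf u=R_h(z)e^{-ik\cdot x}$, and let $u_0$, $\mathsf u_0$ be the corresponding free solutions. For $F=\int ue^{-ik\cdot x}dx$, the resolvent identity reads
\[
F-F^c=-\int_{\square_c}\Big(\nabla\mathsf u\cdot(G_h-G_h^c)\nabla u^c-z(w_h-w_h^c)\,\mathsf u\,u^c\Big).
\]
We apply Lemma \ref{lem:twoscale} with $j=4$, with $p=0$ for $\mathsf u$ and $p=-2d-2$ for $u$. Note that $(u^c,\Phi^c)$ has the same law as $(u,\Phi)$. We also freeze $u_0$, $\mathsf u_0$ and their gradients at $hc$. This gives
\[
F-F^c=-h^d\big(\nabla\mathsf u_0\cdot A_c\nabla u_0-zb_c\mathsf u_0u_0\big)(hc)+\mathrm{err}_c,\qquad\sum_c\E|\mathrm{err}_c|^2\leq Ch^{d+\frac14}\eta^{-C}\jp k^C\|f\|_N^2 .
\]
The Fourier mode $e^{ix\cdot\xi}$ of $f$ contributes to the bracket the term
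\[
e^{ix\cdot(\xi-k)}\frac{k\cdot A_c\xi-zb_c}{(|k|^2-z)(|\xi|^2-z)}.
\]
Since $\chi(|\xi|^2)=0$, the Helffer--Sj\"ostrand integral turns this fraction into
\[
\chi(|k|^2)\frac{k\cdot A_c\xi-|k|^2b_c}{|\xi|^2-|k|^2}.
\]
We now use \eqref{mart}, stationarity, and Parseval's formula for the sum over $c$, which is exact since $h\supp\hat f\subset{]-\pi,\pi[^d}$. We obtain
\[
\Var\Big(\int ve^{-ik\cdot x}dx\Big)=h^d\chi(|k|^2)^2\int\frac{\E\big|k\cdot\mathsf A\xi-|k|^2\mathsf b\big|^2}{(|\xi|^2-|k|^2)^2}|\hat f(\xi)|^2d\xi+O\big(h^{d+\frac18}\jp k^C\mathcal N^2\big).
\]
We insert this in \eqref{Xvar}, with $\Lambda=2h^{-\epsilon}$ and $\epsilon$ small, and integrate in polar coordinates. The cross term is odd in $k$, so the main term is $h^dX_0$ by \eqref{def:Gamma}.
\end{proof}

\subsection{Homogenization in weakly excited states}

From now on, functions take their values in $\F$. Given a cube $B$ of side $L$, we write $3B$ for the concentric cube of side $3L$, $\|\cdot\|_B$ for the norm of $L^2(B;\F)$, and $\bar v$ for the solution of $\Delta\bar v=0$ in $B$ with $\bar v=v$ on $\partial B$. The norm of $\dot H^{-1}(3B)$ is dual to $\|\nabla\cdot\|_{3B}$ on $H^1_0(3B;\F)$.

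\begin{lemma}\label{lem:meyers}
There exist $\alpha,C>0$, independent of $B$, such that for measurable $\mathcal O\subset B$ and $v\in H^1(3B;\F)$,
\begin{align*}
\|\nabla v\|_{\mathcal O}+\|\nabla\bar v\|_{\mathcal O}&\leq C(|\mathcal O|/|B|)^\alpha\|\nabla v\|_{3B}+C\|\dv G\nabla v\|_{\dot H^{-1}(3B)},\\
\|v\|_{\mathcal O}&\leq(|\mathcal O|/|B|)^{1/2}\|v\|_B+CL\|\nabla v\|_B .
\end{align*}
The same holds with $G_*$ in place of $G$.
\end{lemma}

\begin{proof}
The second inequality follows from the Poincar\'e inequality. For the first, we subtract a function of $H^1_0(3B;\F)$ and assume that $\dv G\nabla v=0$. Only finitely many cells influence $G$ on $3B$. Fixing their configuration and expanding in a basis of the other factors, we are reduced to scalar functions. By Meyers' theorem \cite{Mey} there is $p>2$ such that $(\fint_B|\nabla v|^p)^{1/p}\leq C(\fint_{3B}|\nabla v|^2)^{1/2}$. The same bound holds for $\nabla\bar v$, by odd reflection and the Calder\'on--Zygmund inequality for $\Delta(\bar v-v)=-\dv\nabla v$. We conclude with H\"older's inequality.
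\end{proof}

The next lemma is where we use that dilations preserve the homogenized coefficients. For a block $B$ we set
\[
\mathcal D(v)=\|\dv G\nabla v\|^2_{\dot H^{-1}(3B)}+L^{-d}\|\Nb_B^{1/2}\nabla v\|_B^2 .
\]

\begin{lemma}\label{lem:block}
Let $\kappa>0$. There is $C_\kappa$ such that for all large $L$ and all $v\in H^1(3B;\F)$,
\begin{align}
\Big|\int_B\ip{[G,J]\nabla v}{\nabla v}\Big|&\leq\kappa\|\nabla v\|_{3B}^2+C_\kappa\mathcal D(v),\label{bl1}\\
L^{-d}\Big\|\int_BG\nabla v\Big\|^2&\leq\int_B\ip{G\nabla v}{\nabla v}+\kappa\|\nabla v\|_{3B}^2+C_\kappa\mathcal D(v).\label{bl2}
\end{align}
Moreover, for $X=w-1$ or $X=[w,J]$,
\begin{equation}\label{bl3}
\Big|\int_B\ip{Xv}v\Big|\leq C\|v\|_B\big(L^{-1}\|v\|_B+L^{-d/2}\|\Nb_B^{1/2}v\|_B+L\|\nabla v\|_B\big).
\end{equation}
\end{lemma}

\begin{proof}
\stepp In \eqref{bl3} we can replace $v$ by its average on $B$, which costs the last term. The points at distance less than $1$ from $\partial B$ give the first term. For the other points we apply Lemma \ref{lem:local}(i) and the Cauchy--Schwarz inequality in $x$. This is allowed because $\ip{X(x)\Psi}\Psi=0$, by \eqref{naive} and the identity $\E_sw=1$.

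\stepp Fix a small real $s$ and $\delta>0$. Under $\PP_s$ the homogenized matrix is $\Id$. So the gradient of the corrector is a limit of gradients of stationary fields, and the flux minus $e_i$ is a limit of divergences of stationary skew-symmetric fields (this is the Weyl decomposition, see \cite[Chapter 7]{JKO}). By density and mollification, we find stationary fields $\phi_i$ and skew-symmetric $\sigma_i$ such that
\[
\rho_i=G(e_i+\nabla\phi_i)-e_i-\dv\sigma_i\qquad\text{satisfies}\qquad\E_s|\rho_i|^2\leq\delta^2 .
\]
We can take these fields bounded with bounded gradients, and depending only on the grains within a fixed distance of $x$. We conjugate them, together with $G$, as in \eqref{naive}, and we keep the notation $\phi_i,\sigma_i,\rho_i$. Then $\|\rho_i(x)\Psi\|\leq\delta$.

Let $\vartheta$ be a cut-off with $|\nabla\vartheta|\leq C/(\delta L)$, equal to $0$ within distance $\delta L$ of $\partial B$ and to $1$ beyond distance $2\delta L$. For $\tilde v=\bar v+\vartheta\phi_i\partial_i\bar v$ we have
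\begin{gather*}
G^{(s)}\nabla\tilde v=\nabla\bar v+\dv(\sigma_i\vartheta\partial_i\bar v)+\mathsf r_s,\\
\mathsf r_s=(1-\vartheta)(G^{(s)}-\Id)\nabla\bar v+\vartheta\rho_i\partial_i\bar v+(\phi_iG^{(s)}-\sigma_i)\nabla(\vartheta\partial_i\bar v).
\end{gather*}
The first term of $\mathsf r_s$ is estimated by Lemma \ref{lem:meyers}, and the third by the interior regularity of $\bar v$. For the second we use Lemma \ref{lem:local}(i). For large $L$, all the cells on which $\vartheta(x)\rho_i(x)$ acts belong to $B$, and each cell is involved for a set of points $x$ of bounded volume. By the mean value property and the minimality of harmonic extensions,
\[
\sum_{c\in B}\,\sup_{\supp\vartheta}\|\Nb_c\nabla\bar v\|^2\leq C(\delta L)^{-d}\sum_{c\in B}\|\Nb_c\nabla\bar v\|_B^2\leq C(\delta L)^{-d}\|\Nb_B^{1/2}\nabla v\|_B^2 .
\]
Altogether,
\begin{equation}\label{rs}
\|\mathsf r_s\|_B\leq(C\delta^\alpha+C_{s,\delta}L^{-1})\|\nabla v\|_{3B}+C_{s,\delta}\mathcal D(v)^{1/2}.
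\end{equation}

\stepp Let $v_s$ be the $G^{(s)}$-harmonic function in $B$ equal to $v$ on $\partial B$. The field $\dv(\sigma_i\vartheta\partial_i\bar v)$ is divergence free and compactly supported in $B$, so it is orthogonal to all gradients. Hence $\|\nabla(v_s-\tilde v)\|_B\leq C\|\mathsf r_s\|_B$, and for any $\varphi\in H^1(B;\F)$,
\begin{equation}\label{flux}
\int_B\ip{G^{(s)}\nabla v_s}{\nabla\varphi}=\int_B\ip{\nabla\bar v}{\nabla\varphi}+O(\|\mathsf r_s\|_B\|\nabla\varphi\|_B).
\end{equation}
With $\varphi=\bar v$ we see that the energy of $v_s$ is $\|\nabla\bar v\|_B^2+O(\|\mathsf r_s\|_B\|\nabla v\|_B)$. The main term does not depend on $s$. Now $v_s$ minimizes the energy for $G^{(s)}$, while for $s=0$ the energy of $v$ exceeds that of $v_0$ by at most $C\mathcal D(v)$. Therefore
\[
\int_B\ip{(G^{(s)}-G)\nabla v}{\nabla v}\geq-C(\|\mathsf r_s\|_B+\|\mathsf r_0\|_B)\|\nabla v\|_B-C\mathcal D(v).
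\]
We use this for $s$ and $-s$, together with $G^{(s)}-G=s[G,J]+O(s^2)$. We choose $s$ small, then $\delta$ small, then $L$ large, and \eqref{bl1} follows from \eqref{rs}.

Finally, \eqref{flux} with $s=0$ and $\varphi$ affine gives
\[
L^{-d/2}\Big\|\int_BG\nabla v\Big\|\leq\|\nabla\bar v\|_B+C\|\mathsf r_0\|_B+C\mathcal D(v)^{1/2}.
\]
Since $\|\nabla\bar v\|_B^2\leq\int_B\ip{G\nabla v}{\nabla v}+C\|\mathsf r_0\|_B\|\nabla v\|_B$, we get \eqref{bl2}.
\end{proof}

We now sum over the blocks. We denote by $\K_h$ the space $H^1(\R^d;\F)$ with the norm $\|U\|_{\K_h}^2=h^{-2}\|\nabla U\|^2+\|U\|^2$.

\begin{proposition}\label{prop:small}
Let $\kappa>0$. If $L$ is large enough, there is $C$ such that the following holds. For $h\in{]0,1]}$ and $U\in\K_h$, set
\[
\mathcal R=(\kappa+Ch)\|U\|_{\K_h}^2+Ch^{-2}\|\dv G\nabla U\|_{H^{-1}}^2 .
\]
Then
\begin{equation}\label{sm1}
h^{-2}|\ip{\dot G\nabla U}{\nabla U}|+|\ip{\dot wU}U|\leq\mathcal R .
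\end{equation}
Let $Z(x)$ and $\mathsf e(x)$ be commuting selfadjoint operators, constant on each block, with $Z$ admissible for that block and $\|\mathsf e\|\leq1$. Then
\begin{equation}\label{sm2}
2h^{-1}|\ip{e_1\cdot G\nabla U}{\mathsf eZ^2U}|\leq h^{-2}\ip{G\nabla U}{\nabla U}+\ip{wU}U+\mathcal R .
\end{equation}
\end{proposition}

\begin{proof}
\stepp Let $Y$ be admissible for $B$ and let $v=YU$. By \eqref{adm},
\[
\mathcal D(v)\leq2\|\dv G\nabla U\|_{\dot H^{-1}(3B)}^2+o(1)\|\nabla U\|_{3B}^2,\qquad L^{-d/2}\|\Nb_B^{1/2}v\|_B\leq o(1)\|U\|_B .
\]
We also have $\sum_B\|\cdot\|^2_{\dot H^{-1}(3B)}\leq C_L\|\cdot\|^2_{H^{-1}}$. We apply Lemma \ref{lem:block} with a small multiple of $\kappa$. Since $C_\kappa$ does not depend on $L$, the error terms in \eqref{bl1} and \eqref{bl2}, multiplied by $h^{-2}$, and the right-hand side of \eqref{bl3} have a sum over $B$ which is at most a small multiple of $\mathcal R$, if $L$ and then $C$ are large.

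\stepp By Proposition \ref{prop:W} we have $\dot G=Z_B[G,J]Y_B+o(1)$ on $B$, except on a layer of relative volume $O(1/L)$, where both sides are bounded independently of $L$. The layer is handled by Lemma \ref{lem:meyers}. For the main term we use the polarization identity and apply \eqref{bl1} with the admissible operators $(Z_B+i^kY_B)/2$, $0\leq k\leq3$. The same argument applies to $\dot w$ with \eqref{bl3}. This proves \eqref{sm1}.

\stepp For \eqref{sm2} let $v=ZU$ on $B$, and let $v_B$ be its average. Up to an error $(o(1)+CLh)\|U\|^2_{\K_h}$, the left-hand side is at most the sum over $B$ of
\[
2h^{-1}\Big\|\int_BG\nabla v\Big\|\,\|v_B\|\leq h^{-2}L^{-d}\Big\|\int_BG\nabla v\Big\|^2+\|v\|_B^2 .
\]
By \eqref{bl2} and \eqref{bl3}, this is at most $\int_B\big(h^{-2}\ip{G\nabla v}{\nabla v}+\ip{wv}v\big)$ plus the above errors. Finally $ZGZ\leq G+o(1)$ and $ZwZ\leq w+o(1)$, since $Z$ commutes with $G^{1/2}$ and $w^{1/2}$ up to $o(1)$.
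\end{proof}

\section{The commutators method}\label{sec:mourre}

\subsection{Abstract uniform estimates}

We use a variant of the method of Mourre \cite{Mou} and Jensen, Mourre and Perry \cite{JMP}. As in \cite{Roy}, it applies to the inverse of a dissipative operator depending on parameters. We have no conjugate operator, only a smooth deformation which preserves a matrix element.

\begin{theorem}\label{th:abstract}
Let $\K$ be a Hilbert space, $\mathcal P\subset\R^j$ an open set and $p_0\in\overline{\mathcal P}$. Let $Q(s,p)\in\mathcal L(\K,\K^*)$ be smooth near $(0,p_0)$, and let $f(s),g(s)\in\K^*$ be smooth near $0$. Assume that for $p\in\mathcal P$ the operator $Q(s,p)$ is invertible, that $\Im\ip{Q(s,p)u}u\leq0$, and that
\[
F(p)=\ip{Q(s,p)^{-1}f(s)}{g(s)}
\]
does not depend on $s$. Assume finally that, for some $c_0,C_0>0$ and all $u\in\K$,
\begin{equation}\label{mourre}
\Re\ip{\partial_sQ(0,p_0)u}u\geq c_0\|u\|_\K^2-C_0\|Q(0,p_0)u\|^2_{\K^*}.
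\end{equation}
Then there is $r_0>0$ such that for all $\beta$ and all $p\in\mathcal P$ with $|p-p_0|<r_0$,
\[
|\partial^\beta F(p)|\leq C_\beta\|f\|_{C^{|\beta|+3}}\|g\|_{C^{|\beta|+3}} .
\]
The constants $r_0$ and $C_\beta$ depend only on $c_0$, $C_0$, the neighborhoods and bounds for the derivatives of $Q$.
\end{theorem}

The proof is given in Section \ref{sec:abstract}.

\subsection{Application to the random operator}

We prove both parts of Proposition \ref{prop:smooth} together. For (i) we set $\nu=0$ and $\xi=\xi_0=0$, and the parameter is $z$, close to $1$. For (ii) we set $\nu=1$, and the parameter is $(z,\xi)$, close to $(1,\xi_0)$ for some $|\xi_0|\leq\frac52$. By compactness it suffices to treat each $\xi_0$ separately. Our assumptions are invariant under rotations, so we can assume that $\xi_0=|\xi_0|e_1$. In both cases $\mathcal P$ is defined by $\Im z>0$. The parameters $\kappa$ and $L$ of Proposition \ref{prop:small} will be fixed at the end.

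We first construct the gauge. The slab number $k$ is $\{kL\leq x_1<(k+1)L\}$. We define the following functions of the set $S$ of excited cells. Let $p_k^-$ be $1$ if $S$ meets a slab of number at most $k-2$, and $0$ otherwise. Let $p_k^+$ be defined in the same way with the numbers at least $k+2$. We set
\[
\lambda_k=1-\tfrac23(p_k^-+p_k^+),\qquad Z_k=\Big(1+\gamma\max_{B\subset\text{slab }k}\Nb_B\Big)^{-1}.
\]
By Lemma \ref{lem:local}(ii), $Z_k$ is admissible for every block of slab $k$. We regard $p^\pm$, $\lambda$ and $Z$ as functions of $x_1$ which are constant on slabs, and we set
\[
\Theta(x)=\frac23\int_{-\infty}^{x_1}p^--\frac23\int_{x_1}^{+\infty}p^++\int_{-\infty}^{x_1}\lambda(1-Z^2).
\]
These integrals are finite for each finite $S$.

\begin{lemma}\label{lem:gauge}
We have $\Theta(x)\Psi=0$ and $\partial_1\Theta=1-\lambda Z^2$. Let $x$ be in slab $k$, and let $S'$ be obtained from $S$ by removing the cells of the slabs $k-1$, $k$, $k+1$. Then $|\Theta(x,S)-\Theta(x,S')|\leq14L$.
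\end{lemma}

\begin{proof}
The first two properties follow from the definition. The first two integrals are the same for $S$ and $S'$. Consider the third integrand on a slab $j$ with $|j-k|\geq2$. The value of $Z_j$ is the same for $S$ and $S'$, and it is $1$ unless slab $j$ meets $S'$. The value of $\lambda_j$ can only change if $p_j^-(S')=0$ or $p_j^+(S')=0$. Among the slabs which meet $S'$, this leaves at most the first two and the last two. So the integrand, which is bounded by $1$, changes on at most seven slabs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
\stepp Let $V_s(x)=e^{ish|\xi_0|\Theta(x)}$. This unitary operator preserves $\K_h$, commutes with $\Pi$ and fixes $\Psi$. We set
\begin{align*}
G^s(x)&=V_s(x)^*W(s)^*G(x)W(s)V_s(x)+G_\lr(e^{-s}x),\\
\nabla_s&=V_s^*(h^{-1}\nabla+ie^{-s}\xi)V_s=h^{-1}\nabla+ie^{-s}\xi+is\xi_0(1-\lambda Z^2),
\end{align*}
and we define $w^s$ like $G^s$. We define $Q(s,z,\xi)\in\mathcal L(\K_h,\K_h^*)$ by
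\[
\ip{Qu}u=e^{2s}\ip{G^s\nabla_su}{\nabla_su}-z\ip{w^su}u-i\nu\|\Pi u\|^2 .
\]
For $x$ in slab $k$, the operator $W(s)^*G(x)W(s)$ acts only on the slabs $k-1$, $k$, $k+1$. By Lemmas \ref{lem:local}(ii) and \ref{lem:gauge}, in the definitions of $G^s$ and $w^s$ we can therefore replace $\Theta(x)$ by an operator of norm at most $14L$. So for fixed $L$ each derivative of $Q$ is bounded uniformly in $h\in{]0,1]}$. For $\Im z>0$ we have $\Im\ip{Qu}u\leq0$, and $Q$ is invertible by the Lax--Milgram theorem.

\stepp Let $T_sf=e^{-ds/2}f(e^{-s}\cdot)$. We take $g(s)=T_sg\otimes\Psi$. We take $f(s)=w^s(T_sf\otimes\Psi)$ in case (i), and $f(s)=T_sf\otimes\Psi$ in case (ii). Then $F=\ip{Q^{-1}f(s)}{g(s)}$ does not depend on $s$. Indeed, conjugation by $W(s)V_s$ turns it into a matrix element on $L^2(\R^d;\F_s)$, hence on $L^2(\R^d\times\Omega,dx\otimes\PP_s)$ by Section \ref{sec:law}. By (H3), the change of variables $(x,\omega)\mapsto(e^sx,D_s\omega)$ then brings us back to $s=0$.

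In case (i) we have $F=h^2\E\ip{(P-h^2z)^{-1}f}g$. In case (ii), let $Q_0$ be the operator $Q$ at $s=0$ without the term $-i\Pi$. At $s=0$ we have $Q^{-1}=Q_0^{-1}+iQ_0^{-1}\Pi Q^{-1}$. Composing with $\Pi$ on both sides, we get
\[
F(z,\xi)=\int\big(M_h(z,\xi+k/h)-i\big)^{-1}\hat f(k)\overline{\hat g(k)}\,dk .
\]
We take for $f=g$ a normalized Gaussian whose width tends to infinity. The norms of $\partial_s^jT_sf$ in $L^2$ do not depend on the width. For fixed $h$ and $\Im z>0$, the derivatives of $F$ converge to those of $(M_h-i)^{-1}$. Thus both statements follow from Theorem \ref{th:abstract}, once we prove \eqref{mourre} uniformly for small $h$.

\stepp From now on $Q$ and $\partial_sQ$ are evaluated at $(0,1,\xi_0)$. For $u\in\K_h$ we set
\[
U=e^{ihx\cdot\xi_0}u,\qquad\mathcal E=h^{-2}\ip{G_*\nabla U}{\nabla U},\qquad\mathcal W=\ip{w_*U}U .
\]
Then $\mathcal E+\mathcal W\simeq\|u\|_{\K_h}^2$. We call a quantity \emph{negligible} if, for $h$ small enough, it is bounded by $C\kappa\|u\|_{\K_h}^2+C'\|Qu\|_{\K_h^*}^2$, where $C$ is independent of $\kappa$, $L$, $h$, and $C'$ is independent of $h$. The real and imaginary parts of $\ip{Qu}u$ give
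\begin{equation}\label{reim}
|\mathcal E-\mathcal W|+\nu\|\Pi U\|^2\leq2\|Qu\|_{\K_h^*}\|u\|_{\K_h}.
\end{equation}
Since $\partial_s\nabla_s=-i\xi_0\lambda Z^2$ at our point, we have
\begin{multline}\label{dQ}
\ip{\partial_sQu}u=2\mathcal E+h^{-2}\ip{(\dot G-x\cdot\nabla G_\lr)\nabla U}{\nabla U}-\ip{(\dot w-x\cdot\nabla w_\lr)U}U\\
-2h^{-1}|\xi_0|\Re\ip{e_1\cdot G\nabla U}{i\lambda Z^2U}+O(Lh)\|u\|_{\K_h}^2 .
\end{multline}

\stepp We have $\|\cdot\|_{\K_h}\leq h^{-1}\|\cdot\|_{H^1}$, so the definition of $Q$ gives
\[
h^{-1}\|\dv G_*\nabla U\|_{H^{-1}}\leq C\|Qu\|_{\K_h^*}+Ch\|u\|_{\K_h}.
\]
Let $\kappa'>0$. We apply Lemma \ref{lem:meyers} to $G_*$, with $\mathcal O$ a large ball and $B$ a much larger cube. This gives
\[
h^{-1}\|\jp x^{-\rho_0}\nabla U\|+\|\jp x^{-\rho_0}U\|\leq(\kappa'+C_{\kappa'}h)\|u\|_{\K_h}+C_{\kappa'}\|Qu\|_{\K_h^*}.
\]
We choose $\kappa'$ after $\kappa$ and $L$. Then the long range terms in \eqref{dQ} are negligible. Since $G=G_*-G_\lr$, the quantity $\mathcal R$ of Proposition \ref{prop:small} is negligible too. By \eqref{sm1}, so are the terms in $\dot G$ and $\dot w$.

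\stepp It remains to estimate the term in $|\xi_0|$, which is only present when $\nu=1$. We write $\lambda=p^0+\frac13\mathsf e$, where $p^0=(1-p^-)(1-p^+)$ and $\mathsf e$ takes its values in $\{0,\pm1\}$. If $S\neq\emptyset$, the set of $x_1$ for which $p^0=1$ has length at most $3L$. We apply the one-dimensional inequality $\|\varphi\|_\infty^2\leq2\|\varphi\|\|\varphi'\|$ to the component of $U$ in each $\F^S$, and we sum over $S$. This yields
\[
\|p^0U\|^2\leq\|\Pi U\|^2+6L\|U\|\|\nabla U\|\leq\|\Pi U\|^2+CLh\|u\|^2_{\K_h}.
\]
By \eqref{reim}, the contribution of $p^0$ to \eqref{dQ} is negligible. By \eqref{sm2}, that of $\frac13\mathsf e$ is at most $\frac13|\xi_0|(\mathcal E+\mathcal W)$ in absolute value, up to a negligible term. Using \eqref{reim} once more, we obtain
\[
\ip{\partial_sQu}u\geq\Big(1-\frac{|\xi_0|}3\Big)(\mathcal E+\mathcal W)-C\kappa\|u\|_{\K_h}^2-C'\|Qu\|^2_{\K_h^*}.
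\]
Since $|\xi_0|<3$, this gives \eqref{mourre} if we choose $\kappa$ small, then $L$ large, then $h_0$ small.
\end{proof}

\subsection{Proof of the abstract estimates}\label{sec:abstract}

\begin{proof}[Proof of Theorem \ref{th:abstract}]
\stepp By continuity there is $r_0>0$ such that \eqref{mourre} holds at $(s,p)$ for $|s|,|p-p_0|<r_0$, with the constants $c_0/2$ and $2C_0$. Let $N=|\beta|+2$. For a function $X$ of $s$ and $\e\geq0$ we set
\[
X_\e(s)=\sum_{k=0}^N\frac{(-i\e)^k}{k!}\partial_s^kX(s),\qquad\text{so that}\qquad(\partial_\e+i\partial_s)X_\e=i\frac{(-i\e)^N}{N!}\partial_s^{N+1}X .
\]
For $p\in\mathcal P$ and $0<\e\leq\e_0$, with $\e_0$ small, we have
\[
-\Im\ip{Q_\e u}u\geq\e\Re\ip{\partial_sQu}u-C\e^2\|u\|^2\geq\e\Big(\frac{c_0}4\|u\|^2-4C_0\|Q_\e u\|^2\Big).
\]
Hence $\|u\|\leq C\e^{-1}\|Q_\e u\|$. The operator $Q_0$ is invertible and each $Q_\e$ is bounded below. By the method of continuity, $Q_\e$ is invertible for all $\e\in[0,\e_0]$, and $\|Q_\e^{-1}\|\leq C/\e$.

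\stepp Let $\theta\in C_0^\infty(]-r_0,r_0[)$ have integral $1$, and let $\ell(s)$ be the linear form $\theta(s)\ip\cdot{g(s)}$. We set
\[
F_\e(p)=\int\ell_\e(s)\big(Q_\e(s,p)^{-1}f_\e(s)\big)\,ds .
\]
For $p\in\mathcal P$ this is smooth up to $\e=0$, and $F_0=F$. When we differentiate in $\e$, we can replace $\partial_\e$ by $\partial_\e+i\partial_s$ under the integral. This produces a factor $\e^N$ and at most two factors $Q_\e^{-1}$. Each derivative in $p$ adds at most one more. Therefore
\[
|\partial_\e\partial_p^\beta F_\e|\leq C\e^{N-2-|\beta|}\|f\|_{C^{N+1}}\|g\|_{C^{N+1}}=C\|f\|_{C^{N+1}}\|g\|_{C^{N+1}} .
\]
The same bound holds for $\partial_p^\beta F_{\e_0}$. We conclude by integrating in $\e$.
\end{proof}

\section{Local decay}\label{sec:time}

\begin{proof}[Proof of Theorem \ref{th:time}]
\stepp For $P_0$, the contribution of $1-\chi(P_0)$ decays faster than any power of $t$, by integrations by parts in $|\xi|$. So we have to estimate the integral of $\chi\varrho$ against $e^{-itE}$ or $\cos(t\sqrt E)$, where $\varrho$ satisfies \eqref{density}. After integrations by parts, the dyadic piece $E\simeq2^{-j}$ contributes respectively
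\[
O\big(2^{-j\frac{d+\alpha}2}\jp{2^{-j}t}^{-d-1}\big)\qquad\text{and}\qquad O\big(2^{-j\frac{d+\alpha}2}\jp{2^{-j/2}t}^{-d-1}\big).
\]
Summing over $j$ gives both estimates.

\stepp Consider the stationary case with $|G-\Id|+|w-1|\leq\delta_0$. In the proof of Proposition \ref{prop:smooth}(i) we replace $W(s)$ by $\bigotimes_c\mathsf o(s)$. Then $\dot G=[G-\Id,J]$ and $\dot w=[w-1,J]$ are $O(\delta_0)$. If $\delta_0$ is small, \eqref{reim} and \eqref{dQ} give \eqref{mourre} for all $h>0$, with uniform constants. (The last two terms of \eqref{dQ} are absent since $\xi_0=0$.) The derivatives of $Q$ are also bounded uniformly for $h>0$. Hence the mean spectral measure has a smooth density on $]0,\infty[$, whose $k$-th derivative is $O(E^{-1-k})\|f\|_{k+3}\|g\|_{k+3}$. By integrations by parts, the contribution of $1-\chi(P)$ decays faster than any power of $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
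Let $h=|\xi|$, and let $I\subset{]\frac14,\infty[}$ be a compact interval whose interior contains $\supp\chi$. By Theorem \ref{th:dyson}, $\Re M(\cdot+i0,\xi)$ has derivative $-1+O(h^\alpha)$ on $h^2I$, where it has a unique zero $E(\xi)=h^2+O(h^{2+\alpha})$. We set $E=E(\xi)+\Gamma_\xi y$, so that $|y|\leq Ch^{-d}$ on $h^2I$. We write
\[
M(E+i0,\xi)=-\Gamma_\xi\big(a(y)y+ib(y)\big),\qquad\tilde\chi(y)=\chi(E/h^2),
\]
with $a$ and $b$ real. By Theorem \ref{th:dyson}, the functions $a-1$, $b-1$ and $\tilde\chi-1$ are $O(h^\alpha+h^d|y|)$, and their derivatives of positive order are $O(h^d)$. Moreover $a=1+O(h^\alpha)$, so $a^2y^2+b^2\simeq1+y^2$. In the variable $y$, the measure $\chi(E/h^2)\,d\mu_\xi$ has the density
\[
\frac{\tilde\chi\,b}{\pi(a^2y^2+b^2)}=\frac1{\pi(1+y^2)}+\mathsf r(y).
\]
On $h^2I$, the function $\mathsf r$ and each of its derivatives are $O\big((h^\alpha+h^d|y|)\jp y^{-2}\big)$. Outside this interval we have $|y|\geq h^{-d}/C$, and they are $O(y^{-2})$. So they are all $O(h^\alpha)$ in $L^1(\R)$. We conclude by taking the Fourier transform at the point $t\Gamma_\xi$.
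\end{proof}

\begin{thebibliography}{AKM}

\bibitem[AKM]{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Grundlehren 352, Springer, 2019.

\bibitem[AS]{AS} S. Armstrong and C. Smart, Quantitative stochastic homogenization of convex integral functionals, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[BG]{BG} A. Benoit and A. Gloria, Long-time homogenization and asymptotic ballistic transport of classical waves, arXiv:1701.08600.

\bibitem[BSW]{BSW} M. Biskup, M. Salvi and T. Wolff, A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts, Comm. Math. Phys. 328 (2014).

\bibitem[BH]{BH} J.-F. Bony and D. H\"afner, Local energy decay for several evolution equations on asymptotically Euclidean manifolds, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Bc]{Bou} J.-M. Bouclet, Low frequency estimates and local energy decay for asymptotically Euclidean Laplacians, Comm. Partial Differential Equations 36 (2011).

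\bibitem[BB]{BB} J.-M. Bouclet and N. Burq, Sharp resolvent and time-decay estimates for dispersive equations on asymptotically Euclidean backgrounds, Duke Math. J. 170 (2021).

\bibitem[Bg]{Bg} J. Bourgain, On a homogenization problem, J. Stat. Phys. 172 (2018).

\bibitem[CFS]{CFS} F. Constantinescu, J. Fr\"ohlich and T. Spencer, Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice, J. Stat. Phys. 34 (1984).

\bibitem[DG]{DG} M. Duerinckx and A. Gloria, Large-scale dispersive estimates for acoustic operators: homogenization meets localization, arXiv:2304.14046.

\bibitem[DGR]{DGR} M. Duerinckx, A. Gloria and M. Ruf, A spectral ansatz for the long-time homogenization of the wave equation, arXiv:2303.07684.

\bibitem[DS]{DS} M. Duerinckx and C. Shirley, A new spectral analysis of stationary random Schr\"odinger operators, arXiv:2004.12025.

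\bibitem[ESY]{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, Acta Math. 200 (2008).

\bibitem[EY]{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. 53 (2000).

\bibitem[FR]{FR} R. Fahs and J. Royer, Local decay and asymptotic profile for the damped wave equation in the asymptotically Euclidean setting, arXiv preprint.

\bibitem[GO]{GO} A. Gloria and F. Otto, The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations, arXiv:1510.08290.

\bibitem[JMP]{JMP} A. Jensen, \'E. Mourre and P. Perry, Multiple commutator estimates and resolvent smoothness in quantum scattering theory, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 41 (1984).

\bibitem[JKO]{JKO} V. Jikov, S. Kozlov and O. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.

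\bibitem[KL]{KL} J. Kim and M. Lemm, On the averaged Green's function of an elliptic equation with random coefficients, Arch. Ration. Mech. Anal. 234 (2019).

\bibitem[Ll]{Llo} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, J. Phys. C 2 (1969).

\bibitem[LS]{LS} J. Lukkarinen and H. Spohn, Kinetic limit for wave propagation in a random medium, Arch. Ration. Mech. Anal. 183 (2007).

\bibitem[Me]{Mey} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[Mk]{Moo} A. Mookerjee, A new formalism for the study of configuration-averaged properties of disordered systems, J. Phys. C 6 (1973).

\bibitem[Mo]{Mou} \'E. Mourre, Absence of singular continuous spectrum for certain selfadjoint operators, Comm. Math. Phys. 78 (1981).

\bibitem[OPT]{OPT} S.-J. Oh, F. Pasqualotto and N. Tang, The good commutator approach to global asymptotics for the Schr\"odinger equation with variable coefficients, arXiv:2608.00268.

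\bibitem[Ro]{Roy} J. Royer, Low frequency asymptotics and local energy decay for the Schr\"odinger equation, arXiv preprint, October 2021.

\bibitem[We]{Weg} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981).

\end{thebibliography}

\end{document}
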